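\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
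\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\Spm}{\operatorname{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Simple bounded modules]{Classification of simple bounded generalized Harish-Chandra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B10, Secondary 22E46}

\begin{abstract}
Let $\g$ be a complex reductive Lie algebra and let $\kk$ be a subalgebra which is reductive in $\g$. For every such pair we classify the simple $(\g,\kk)$-modules with bounded $\kk$-multiplicities. The modules with a given annihilator lie in finitely many coherent families. Inside a family they are parametrized by an integral point of a torus and a chamber of a hyperplane arrangement, subject to at most one condition for each simple root of $\kk$ (Theorem \ref{main}). We characterize the primitive ideals which carry a family by their nilpotent orbits (Theorem \ref{exist}), and we show that the hyperplanes are exactly those produced by parabolic induction (Theorem \ref{walls}).

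In the last section we treat the Weyl algebra of an arbitrary multiplicity free symplectic representation. There we construct the families explicitly and give a formula for the $\kk$-character of every simple module.
\end{abstract}
\maketitle

\section{Introduction}

Let $\kk$ be a subalgebra of a complex reductive Lie algebra $\g$ which is reductive in $\g$. A \emph{$(\g,\kk)$-module} is a $\g$-module which is a direct sum of simple finite dimensional $\kk$-modules. It is \emph{bounded} if their multiplicities have a common bound. Penkov and Serganova \cite{PS} began the general study of simple bounded modules, and the central problem of the subject is to classify them.

So far this has been done only for special pairs. For a Cartan subalgebra it is the theorem of Mathieu \cite{M}. The case $\kk=\fsl(2)$ occupies the second half of \cite{PS}. Four series of pairs are treated in \cite{Pe1}, and the closely related equivariant $\cD$-modules on spherical vector spaces in \cite{LW}. For a symmetric subalgebra all simple modules are known, but the bounded ones have not been described systematically, see \cite[Section 6]{PS}. For arbitrary $\kk$ there is a classification of modules with generic minimal $\kk$-type \cite{PZ}, and there are criteria for boundedness in terms of the annihilator \cite{PS,Pe2,Ki1}. These criteria do not say whether a module with a given annihilator exists, or how many there are.

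In this paper we give a classification for all pairs $(\g,\kk)$. To a primitive ideal $I$ we attach a finite set of \emph{coherent families}. A family consists of an affine space $\bA$ of weights of $\kk$, a lattice $\Lambda$ of translations of $\bA$, and a simple $\g$-module $L(\lambda)$ with annihilator $I$ for general $\lambda\in\bA$. The torus $\bA/\Lambda$ contains finitely many distinguished divisors, the \emph{walls}. The walls through a point $t\in\bA/\Lambda$ cut the dominant cone into chambers. Our first main result, Theorem \ref{main}, is a bijection
\[
\left\{\begin{array}{c}\text{simple bounded $(\g,\kk)$-modules}\\ \text{with annihilator $I$}\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{a family, an integral point $t$,}\\ \text{an admissible chamber $C$ of $t$}\end{array}\right\}.
\]
Admissibility only concerns those simple roots of $\kk$ which are parallel to $\bA$. If there are none, integrality is the only obstruction to existence. Outside a hypersurface, the $\kk$-multiplicities of the module are given by a periodic function attached to the family, restricted to $C$.

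Our second main result identifies the data in this bijection. The ideal $I$ has a family exactly when $\kk$ acts coisotropically on its nilpotent orbit and the general element of the projection of this orbit to $\kk^*$ is semisimple. The family is then unique up to translation and the Weyl group (Theorem \ref{exist}). A divisor is a wall exactly when its general point occurs in a simple quotient of a parabolically induced module (Theorem \ref{walls}).

As an application we carry out the program suggested in \cite[Section 10]{PS} for the Weyl algebras of the multiplicity free symplectic representations classified by Knop \cite{Kn2}. Here the families are read off from the weights of the representation, and we obtain exact $\kk$-characters. For a general ideal $I$ our multiplicity formula excludes a hypersurface, and we do not tabulate the lattices and walls pair by pair.

Several ideas are borrowed. Coherent families are due to Mathieu. The description of simple modules by chambers is modelled on the work of Musson and Van den Bergh \cite{MV} for tori. We use the step operators of Mickelsson \cite{Mi} and, in Section \ref{weyl}, the reduction procedure of Knop \cite{Kn1}. That the central characters of $\kk$ in a simple $\g$-module fill out affine subspaces was shown by Kitagawa \cite{Ki2}. The main new ingredient is Lemma \ref{key}, which turns the failure of $\kk$-finiteness into an open condition that can be tested at a general point of a family or of a wall.

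\section{Notation}\label{notation}

The ground field is $\CC$. A \emph{very general} point of an irreducible variety is a point outside a countable union of proper closed subsets.

The center of $\g$ acts by scalars on a simple module, and the study of simple bounded modules reduces to the case of algebraic $\kk$, see \cite[Propositions 4.8, 4.9]{Pe2}. We therefore assume that $\g$ is semisimple and that $\kk$ is the Lie algebra of a connected reductive subgroup $K$ of its adjoint group. The action of $\kk$ on a module need not integrate to $K$.

Fix a triangular decomposition $\kk=\fn^-\oplus\ft\oplus\fn$, with simple roots $\Pi$, Weyl group $W$ and dot action $w\cdot\lambda=w(\lambda+\rho)-\rho$. Let $Q\subset\ft^*$ be the character lattice of the maximal torus, and put $R=U(\ft)=\CC[\ft^*]$. We write $\Delta(\lambda)$ for the Verma module over $\kk$ and $E(\lambda)$ for its simple quotient. Its central character is $\theta_\lambda:Z(\kk)\to\CC$, with kernel $\fm_\lambda$. If $E(\lambda)$ is finite dimensional we call $\lambda$ \emph{dominant} and write $V_\lambda=E(\lambda)$. A weight is \emph{integral} if it is integral on all coroots, and \emph{good} if $\pr{\lambda+\rho}{\beta^\vee}\notin\ZZ_{\le0}$ for all positive roots $\beta$. For $\alpha\in\Pi$, a module is \emph{$\alpha$-finite} if the root vectors $e_\alpha,f_\alpha$ act locally nilpotently.

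Let $I\subset U(\g)$ be a primitive ideal and $X\subset\g^*$ its associated variety, the closure of a nilpotent orbit. Let $\Phi:X\to\kk^*\simeq\kk$ be the moment map and $X_\kk=\overline{\Phi(X)}$. One has
\begin{equation}\label{dim}
\dim X\ \ge\ \dim X_\kk+\dim(X_\kk\cap\ft^*),
\end{equation}
with equality if and only if the action of $K$ is coisotropic \cite{Vi}. A simple $(\g,\kk)$-module with annihilator $I$ is bounded if and only if this action is coisotropic \cite[Theorem 3.1]{Pe2}. In that case $\CC[X]^K$ is finite over $S(\kk)^K$, see \cite{Lo1} and \cite[Section 9]{Ki1}.

From now on $A$ denotes either
\begin{itemize}
\item an infinite dimensional quotient $U(\g)/I$, with $I$ primitive and $X$ coisotropic, or
\item the Weyl algebra $A(V)$ of a multiplicity free symplectic $K$-module $V$, with $X=V$ and with $\kk$ acting through $\fsp(V)\subset A(V)$.
\end{itemize}
Put $Z=A^K$. In both cases $A$ has a smallest nonzero two-sided ideal, and $\gr Z$ is finite over $S(\kk)^K$; for the second case see \cite{Kn1}. Hence $Z$ is finite over $Z(\kk)$, and
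\begin{equation}\label{cone}
\text{the asymptotic cone of the support of $Z$ in $\ft^*$ is } X_\kk\cap\ft^*.
\end{equation}
Our task is to classify the faithful simple $(A,\kk)$-modules, that is, the faithful simple $A$-modules which are direct sums of modules $V_\lambda$.

\section{Preliminary results}

Let $\cO$ be the category of $A$-modules on which $\ft$ acts semisimply and $\fn$ acts locally nilpotently. For $N\in\cO$ let $N^\lambda$ be the $Z$-module of $\fn$-singular vectors of weight $\lambda$.

\begin{lemma}\label{bg}
Let $\lambda$ be good.

{\rm(a)} The functor $N\mapsto N^\lambda$ is exact. It gives a bijection between the simple $N\in\cO$ with $N^\lambda\ne0$ and the simple $Z$-modules annihilated by $\fm_\lambda$.

{\rm(b)} If $w\cdot\lambda$ is also good, then the subcategories of $\cO$ with weights in $\lambda+Q$ and in $w\cdot\lambda+Q$ are equivalent. The equivalence is induced by an equivalence of categories of $\kk$-modules which sends $E(\mu)$ to $E(w\cdot\mu)$.
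\end{lemma}

\begin{proof}
Consider $U(\kk)$-bimodules $\cB$ with $\cB\fm_\lambda=0$ whose adjoint action integrates to $K$. By \cite[Theorem 5.9]{BG}, the functor $\cB\mapsto\cB\otimes_{U(\kk)}\Delta(\lambda)$ is an equivalence onto the category of $\fn$-locally nilpotent weight modules with weights in $\lambda+Q$, and
\begin{equation}\label{inv}
(\cB\otimes_{U(\kk)}\Delta(\lambda))^\lambda=\cB^K.
\end{equation}
This equivalence respects left $A$-module structures. On $(A,U(\kk))$-bimodules the exact functor $\cB\mapsto\cB^K$ is represented by $A/A\fm_\lambda$, whose endomorphism algebra is opposite to $Z/Z\fm_\lambda$. So every simple $Z/Z\fm_\lambda$-module $\sigma$ is $\cB(\sigma)^K$ for a unique simple bimodule $\cB(\sigma)$; this step does not require $\lambda$ to be good. This proves (a). For (b), compose the equivalences for $\lambda$ and $w\cdot\lambda$. The simple bimodule corresponding to $E(\mu)$ depends only on the $W$-orbit of the pair $(\mu,\lambda)$, \cite[Theorems 3.3, 5.6]{BG}.
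\end{proof}

Let $\cX$ be the set of maximal ideals of the finite $R$-algebra $\tilde Z=Z\otimes_{Z(\kk)}R$, with the Zariski topology. Its points are the pairs $x=(\lambda,\sigma)$, where $\sigma$ is a simple $Z$-module annihilated by $\fm_\lambda$. The projection $\cX\to\ft^*$ is closed with finite fibers, and $W$ acts on $\cX$ by $(\lambda,\sigma)\mapsto(w\cdot\lambda,\sigma)$. We call $x$ good if $\lambda$ is good. In this case $L(x)\in\cO$ denotes the simple module with $L(x)^\lambda=\sigma$.

For $\gamma\in Q$ let $S_\gamma$ be the space of \emph{step operators} of weight $\gamma$, that is, of elements $s\in A$ of weight $\gamma$ with $\fn s\subset A\fn$. Then $S_\gamma N^\lambda\subset N^{\lambda+\gamma}$ and $ZR\subset S_0$.

Step operators are constructed as follows. Let $a\in A$ have weight $\gamma$ and lie in a finite dimensional $K$-submodule $F$. For each weight $\eta>\gamma$ of $F$ choose $z_\eta\in Z(\kk)$. Let $\pi\in Z(\kk)R$ be the element which, for every $\mu$, acts on vectors of weight $\mu+\gamma$ as
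\begin{equation}\label{proj}
\prod_{\eta>\gamma}\bigl(z_\eta-\theta_{\mu+\eta}(z_\eta)\bigr).
\end{equation}
The vectors of weight $>\mu+\gamma$ in $F\otimes\Delta(\mu)$ lie in a submodule filtered by sums of copies of $\Delta(\mu+\eta)$, $\eta>\gamma$, and \eqref{proj} annihilates this submodule. So $\pi$ maps the weight space of weight $\mu+\gamma$ to singular vectors. It follows that $\pi a\in S_\gamma$.

\begin{lemma}\label{step}
{\rm(a)} If $N\in\cO$, $v\in N^\lambda$ and $\lambda+\gamma$ is good, then $(Av)^{\lambda+\gamma}=S_\gamma v$.

{\rm(b)} If $\lambda$ is good and $s\in S_0$, then $sq\in ZR+A\fn$ for some $q\in R$ with $q(\lambda)\ne0$.
\end{lemma}

\begin{proof}
If $\lambda+\gamma$ is good, then $\theta_{\lambda+\eta}\ne\theta_{\lambda+\gamma}$ for $\eta>\gamma$. So we can choose the $z_\eta$ such that $\pi$ acts by a nonzero scalar on singular vectors of weight $\lambda+\gamma$. This proves (a).

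For (b) take such a $\pi$ with $\gamma=0$ and $s\in F$. The part of adjoint weight zero in $F\otimes U(\kk)/U(\kk)\fn$ is a finite $R$-module. The operator $\pi$ maps it to the submodule $\mathcal S$ of $\fn$-invariants, and acts on $\mathcal S$ by a polynomial which does not vanish at $\lambda$. So near $\lambda$ the module $\mathcal S$ is a direct summand, with fiber $(F\otimes\Delta(\lambda))^\lambda$. By \eqref{inv} and Nakayama's lemma, $(F\otimes U(\kk))^K$ generates $\mathcal S$ near $\lambda$. Apply this to $\pi(s\otimes1)$ and map to $A/A\fn$.
\end{proof}

\begin{lemma}\label{open}
For every $a\in A$, the good points $x=(\lambda,\sigma)$ with $aL(x)^\lambda\ne0$ form an open subset of the set of good points.
\end{lemma}

\begin{proof}
We may assume that $a$ is a weight vector. Suppose $av\ne0$ with $v\in L(x)^\lambda$. Choose $a'$ of the opposite weight with $a'av=v$. As above, $s=\pi a'a\in S_0$ does not annihilate $v$ for a suitable $\pi$. By Lemma \ref{step}(b), $sq\equiv c\pmod{A\fn}$ for some $q\in R$ and some $c\in ZR$ which acts nontrivially at $x$. At every good point $x'=(\lambda',\sigma')$ where $c$ acts nontrivially we have $aL(x')^{\lambda'}\neq0$.
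\end{proof}

Taking $a$ in the smallest nonzero ideal, we see that faithfulness of $L(x)$ is an open condition. If $n=\pr{\lambda+\rho}{\alpha^\vee}\in\ZZ_{>0}$, then $L(x)$ is $\alpha$-finite if and only if $f_\alpha^nL(x)^\lambda=0$. So for fixed $n$, $\alpha$-finiteness is a closed condition.

\begin{lemma}\label{key}
Let $x=(\lambda,\sigma)$ be good, $\alpha\in\Pi$ and $n=\pr{\lambda+\rho}{\alpha^\vee}\in\ZZ_{>0}$. If $L(x)$ is not $\alpha$-finite, then $S_{-n\alpha}L(x)^\lambda\ne0$. Consequently $L(x')^{\lambda'-n\alpha}\ne0$ for all good points $x'=(\lambda',\sigma')$ in a neighborhood of $x$.
\end{lemma}

\begin{proof}
Put $L=L(x)$, $e=e_\alpha$, $f=f_\alpha$ and take $0\ne v\in L^\lambda$. The $f$-torsion of $L$ is a submodule, so $f$ acts injectively. The vector $f^nv$ generates $L$ over $A$. Over $\fsl(2)$ it generates a simple Verma module, on which $e$ is surjective. Surjectivity of $e$ is preserved by tensoring with finite dimensional modules and by taking quotients. So $e$ is surjective on $L$.

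Choose $u\in L$ of weight $\lambda-n\alpha=s_\alpha\cdot\lambda$ and generalized central character $\theta_\lambda$ with $e^nu=v$. Since $\lambda$ is good, all weights of $U(\kk)u$ are $\le\lambda$. Hence $e_\beta u=0$ for all positive roots $\beta\ne\alpha$. For the Casimir element $\Omega$ of $\kk$, the vector $(\Omega-\theta_\lambda(\Omega))u$ is therefore a nonzero multiple of $feu$, and $feu\ne0$.

Write $u=av$ with $a\in F$ of weight $-n\alpha$. If $\eta>-n\alpha$ and $\theta_{\lambda+\eta}=\theta_\lambda$, then $s_\alpha\cdot\lambda<\lambda+\eta\le\lambda$, which forces $\eta=0$. In \eqref{proj} take $z_0=\Omega$, and for $\eta\ne0$ take $z_\eta$ separating $\theta_{\lambda+\eta}$ from $\theta_\lambda$. The factors with $\eta\ne0$ are invertible on the generalized eigenspace of $\theta_\lambda$. Thus $\pi av\ne0$, and $\pi a\in S_{-n\alpha}$. The last assertion follows from Lemma \ref{open}.
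\end{proof}

\section{Coherent families}

For $\gamma\in Q$ let $\cX_\gamma$ be the set of $x=(\lambda,\sigma)$ such that $\lambda$ and $\lambda+\gamma$ are good and $L(x)^{\lambda+\gamma}\ne0$. For such $x$ put
\[
\tau_\gamma x=(\lambda+\gamma,\ L(x)^{\lambda+\gamma}).
\]
By Lemmas \ref{step} and \ref{open}, $\cX_\gamma$ is open in the set where $\lambda$ and $\lambda+\gamma$ are good. An element $c\in ZR$ acts nontrivially at $\tau_\gamma x$ if and only if $cS_\gamma L(x)^\lambda\ne0$. So $\tau_\gamma:\cX_\gamma\to\cX_{-\gamma}$ is a homeomorphism with inverse $\tau_{-\gamma}$.

If an irreducible component $Y$ of $\cX$ meets $\cX_\gamma$, then its very general point lies in $\cX_\gamma$, and $\tau_\gamma$ carries $Y$ to a component $\tau_\gamma Y$. We have $\tau_\gamma\tau_\delta=\tau_{\gamma+\delta}$ wherever the left side is defined. If $Y$ has good points, then
\[
\Lambda=\Lambda(Y)=\{\gamma\in Q:\ \tau_\gamma Y=Y\}
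\]
is a group, and $\Lambda(\tau_\gamma Y)=\Lambda(Y)$. Put $\fa=\CC\Lambda$. Let $\Pi_0$ be the set of simple roots orthogonal to $\fa$, and put
\[
\fa_+=\{v\in\RR\Lambda:\ \pr v{\alpha^\vee}>0\text{ for all }\alpha\in\Pi\setminus\Pi_0\}.
\]
Let $\fl$ be the Levi subalgebra with simple roots $\Pi_0$, and $\fu$ the nilradical of $\fl+\fn$.

\begin{definition}
A component $Y$ of $\cX$ is a \emph{coherent family} if it projects onto a translate $\bA$ of $\fa$, the cone $\fa_+$ is nonempty, and for very general $x\in Y$ the point $x$ is good and $L(x)$ is faithful and $\fl$-finite. The families $Y$ and $\tau_\gamma Y$ are called \emph{equivalent}.
\end{definition}

For a simple $N\in\cO$ put $\Spm N=\{(\lambda,N^\lambda):\lambda\text{ good},\ N^\lambda\ne0\}\subset\cX$.

\begin{lemma}\label{dense}
Let $N\in\cO$ be simple, faithful, and generated over $\kk$ by singular vectors of good weights. Then $\Spm N\cap Y$ is dense in some component $Y$ of $\cX$, and $Y$ projects onto a translate of $\fa$. If $N$ is an $(A,\kk)$-module, then $Y$ is a coherent family.
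\end{lemma}

\begin{proof}
An element of $Z(\kk)$ which vanishes on $\Spm N$ annihilates $N$, so it vanishes on $\cX$. Hence the closure of $\Spm N$ has the same dimension as $\cX$ and contains a component $Y$. The points of $\Spm N\cap Y$ which lie on no other component are dense in $Y$, and any two of them are related by $\tau_\gamma$ with $\gamma\in\Lambda$. So the image of $Y$ in $\ft^*$ is stable under $\Lambda$ and lies in the closure of one coset of $\Lambda$. It is therefore a translate of $\fa$.

If $N$ is an $(A,\kk)$-module, the dominant weights in this coset are Zariski dense in it. So $\fa_+\neq\emptyset$. The remaining conditions follow from the remarks after Lemma \ref{open}.
\end{proof}

Let $Y$ be a coherent family and $r=\dim\fa$. Then $r\geq 1$, since $A$ is infinite dimensional. Let $\Sigma$ be the set of $\eta\in Q$ for which $\tau_\eta Y$ is defined. We have $\tau_\eta Y=\tau_{\eta'}Y$ if and only if $\eta-\eta'\in\Lambda$. So $\Sigma$ is a finite union of cosets $\delta_j+\Lambda$, with $\delta_0=0$. Let $d(\eta)$ be the generic value of $\dim\sigma$ on $\tau_\eta Y$, and put $d(\eta)=0$ for $\eta\notin\Sigma$.

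For very general $x=(\lambda,\sigma)\in Y$ the integral roots of $\lambda$ are the roots of $\fl$. So all $\fl$-dominant weights in $\lambda+Q$ are good, their generalized Verma modules are simple, and as a $\kk$-module
\begin{equation}\label{generic}
L(x)\simeq\bigoplus_{\eta\in\Sigma}E(\lambda+\eta)^{\oplus d(\eta)}.
\end{equation}

\begin{lemma}\label{birational}
The projection $Y\to\bA$ is birational.
\end{lemma}

\begin{proof}
The function field $\CC(Y)$ is generated by the scalars $c(x)$ by which those $c\in\tilde Z$ act that are central modulo the ideal of $Y$. By Lemma \ref{step}(b), the trace of an element of $S_0$ on $L(x)^\lambda$ is a rational function on $Y$. For $\gamma\in\Lambda$ choose $s\in S_\gamma$ and $s'\in S_{-\gamma}$ with $\tr(s's)\ne0$. Then $c(\tau_\gamma x)=\tr(s'cs)/\tr(s's)$. So $\tau_\gamma$ is a birational automorphism of $Y$ covering the translation by $\gamma$.

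The branch divisor of the finite extension $\CC(Y)/\CC(\bA)$ is therefore stable under $\Lambda$. Since $\Lambda$ is Zariski dense in $\fa$, this divisor is empty. By purity of the branch locus the extension defines an \'etale cover of the affine space $\bA$, so it is trivial.
\end{proof}

We can now fix a dense open subset $\bA^\circ\subset\bA$ with the following properties.
\begin{itemize}
\item Over $\lambda\in\bA^\circ$ there is exactly one point $(\lambda,\sigma_\lambda)$ of $Y$, and it lies on no other component.
\item There is exactly one point of $\tau_{\delta_j}Y$ over $\lambda+\delta_j$, and its $Z$-module has dimension $d(\delta_j)$.
\item The weight $\lambda$ is good if and only if $\lambda+\delta_j$ is good. In this case $(\lambda,\sigma_\lambda)\in\cX_{\delta_j}$, and $L(\lambda):=L(\lambda,\sigma_\lambda)$ is faithful.
\end{itemize}
We call the good points of $\bA^\circ$ \emph{regular}. For regular points we write $\lambda\sim\mu$ if $L(\lambda)\simeq L(\mu)$. This implies $\mu-\lambda\in\Lambda$.

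If $\lambda$ is regular and $\lambda+\eta$ is good, then $L(\lambda)^{\lambda+\eta}=0$ unless $\eta\in\Sigma$. If $\eta=\delta_j+\gamma$ with $\gamma\in\Lambda$ and $\lambda+\gamma\in\bA^\circ$, then
\begin{equation}\label{mult}
\dim L(\lambda)^{\lambda+\eta}=\begin{cases}d(\eta)&\text{if }\lambda\sim\lambda+\gamma,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{theorem}\label{exist}
Let $A=U(\g)/I$ be as in Section \ref{notation}.

{\rm(a)} If $Y$ is a coherent family, then every component of $\cX$ has the form $w\tau_\eta Y$ with $w\in W$ and $\eta\in\Sigma$.

{\rm(b)} A coherent family exists if and only if the general element of $X_\kk$ is semisimple. In this case $X_\kk=\overline{K\fa}$.
\end{theorem}

\begin{proof}
(a) By \eqref{generic} and faithfulness, an element of $Z$ which vanishes on all $\tau_\eta Y$ is zero. The map from $\cX$ to the maximal spectrum of $Z$ is closed and its fibers are $W$-orbits, so (a) follows.

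(b) We use the following fact, see \cite[Theorem 1.1]{Lo2}. The associated variety of a simple module over a reductive Lie algebra meets the open orbit in the variety of its annihilator, and has at least half the dimension of that orbit.

Let $Y$ be a family. By (a) and \eqref{cone}, $X_\kk\cap\ft^*=W\fa$. By \eqref{generic} the Gelfand--Kirillov dimension of $L(x)$ is at most $r+\dim\fu$, so $\dim X\le2r+2\dim\fu$. Now \eqref{dim} gives $\dim X_\kk\le r+2\dim\fu=\dim K\fa$. As $X_\kk$ is irreducible and contains $K\fa$, we get $X_\kk=\overline{K\fa}$.

Conversely, assume that the general element of $X_\kk$ is semisimple. Let $Y$ be a component of maximal dimension and let $x=(\lambda,\sigma)\in Y$ be very general. By \eqref{cone}, the asymptotic cone of the image of $Y$ contains a component $\fc$ of $X_\kk\cap\ft^*$, and $X_\kk=\overline{K\fc}$. Let $\fl'$ be the centralizer of $\fc$. A coroot which is integral on $\lambda$ is constant on $Y$, so it belongs to $\fl'$. After conjugating $Y$ by $W$ we may assume that $\fl'$ is a standard Levi subalgebra and that $\pr{\lambda+\rho}{\beta^\vee}\notin\ZZ_{<0}$ for all $\beta>0$.

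Regard $\cB=\cB(\sigma)$ as a simple $\g\oplus\kk$-module. Let $I'\supset I$ and $J\subset U(\kk)$ be its left and right annihilators. There are finitely many possibilities for $I'$, and $x$ is very general, so $(I'/I)^K$ vanishes on all of $Y$. If $X'$ is the variety of $I'$, then \eqref{cone} for $U(\g)/I'$ gives $\fc\subset X'_\kk$. Thus $X'_\kk=X_\kk$, and \eqref{dim} gives $\dim X'\ge\dim X$. Hence $I'=I$.

The adjoint action of $\kk$ on $\cB$ is locally finite, so the associated variety of $\cB$ lies in the graph of $-\Phi$. By the fact above, the variety of $J$ lies in $X_\kk$. So its dimension is at most $\dim\kk/\fl'$.

Let $E(\lambda')$ be annihilated by $J$, with $\lambda'$ in the orbit of $\lambda$ under its integral Weyl group. Such a $\lambda'$ exists by Duflo's theorem \cite{J}. The module $E(\lambda')$ is parabolically induced from a simple $\fl'$-module. Its Gelfand--Kirillov dimension is half the dimension of the variety of its annihilator \cite{J}, hence at most $\frac12\dim\kk/\fl'$. So the inducing module is finite dimensional. It follows that $\lambda'=\lambda$, that $\lambda$ is good, and that $\Delta(\lambda)/J\Delta(\lambda)=E(\lambda)$ is $\fl'$-finite.

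Therefore $L(x)=\cB\otimes_{U(\kk)}E(\lambda)$ is faithful and $\fl'$-finite, and it is a direct sum of simple $\kk$-modules with good highest weights. Lemma \ref{dense} applies to it and yields a component $\tau_\eta Y$. Hence $Y$ projects onto a translate of $\fa$, and $\fc=\fa$. In particular $\fc$ is a rational subspace. We can now choose the $W$-conjugate of $Y$ so that, in addition, a general vector in some open cone of the real span of $\fc\cap Q$ is dominant. The same argument shows that this conjugate is a coherent family.
\end{proof}

\section{Classification of simple bounded modules}

Fix a coherent family $Y$. For every $\gamma\in\Lambda$ there is a dense open subset $\bA_\gamma$ of $\bA^\circ\cap(\bA^\circ-\gamma)$ such that, whenever $\lambda$ and $\lambda+\gamma$ are regular,
\begin{equation}\label{edge}
\lambda\sim\lambda+\gamma\iff\lambda\in\bA_\gamma.
\end{equation}
Given a basis of $\Lambda$, choose a hypersurface $B\subset\bA$ containing the complement of $\bA_\gamma$ for each basis vector $\gamma$. A \emph{path} is a finite sequence of points in which consecutive terms differ by a basis vector, up to sign. The points of a path which consists of good points outside $B$ are all equivalent.

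Let $h:\Lambda\to\ZZ$ be a surjective homomorphism, extended linearly to $\fa$. Let $H_0\subset\bA$ be a hyperplane parallel to $\ker h$, and put $H_k=H_0+\gamma$ where $\gamma\in\Lambda$, $h(\gamma)=k$. We call $D=\bigcup_{k\in\ZZ}H_k$ a \emph{divisor}; it is the preimage of a divisor in the torus $\bA/\Lambda$. We need two types of divisors.
\begin{itemize}
\item[(I)] The hyperplane $\ker h$ meets $\fa_+$.
\item[(II)] The form $h$ is a positive multiple of $\alpha^\vee|_\fa$ for a simple root $\alpha$ \emph{which lies in} $\fa$, and $\alpha^\vee$ is integral on $D$.
\end{itemize}
In type I the integral roots of a very general point of $H_k$ are the roots of $\fl$. In type II they are the roots of $\fl$ and $\pm\alpha$, and $\alpha$ is orthogonal to $\Pi_0$. Indeed, for $v\in\fa_+$ the vector $v+s_\alpha v\in\ker h$ is positive on all simple coroots outside $\Pi_0\cup\{\alpha\}$.

Choose $k_0>0$ such that $H_k\not\subset B$ for $|k|\ge k_0$ and, in type II, $\alpha^\vee$ is positive on $H_{k_0}$. Let $\lambda\in H_0$ be very general. Any two points $\lambda+\gamma$ with $h(\gamma)\ge k_0$ are joined by a path of such points. So they all define the same module $L^+$. In type I the points with $h(\gamma)\le-k_0$ likewise define a module $L^-$.

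\begin{definition}
A divisor of type I is a \emph{wall} if $L^+\not\simeq L^-$. A divisor of type II is a \emph{wall} if $L^+$ is $\alpha$-finite.
\end{definition}

By \eqref{edge} and Lemma \ref{open} this does not depend on the very general point $\lambda$. For the same reasons, walls control all regular points:
\begin{itemize}
\item[(W1)] For a wall of type I, no regular point of $H_k$, $k\ge k_0$, is equivalent to a point of $H_{k'}$, $k'\le-k_0$.
\item[(W2)] For a wall of type II, $L(\lambda)$ is $\alpha$-finite for all regular $\lambda\in H_k$, $k\ge k_0$.
\end{itemize}
A wall of type I contains a component of $B$, since otherwise a path would join $L^+$ to $L^-$. For each $\alpha$ there are finitely many divisors of type II. So there are finitely many walls.

Let $t\in\bA/\Lambda$ be a coset which consists of integral weights. The \emph{chambers of $t$} are the connected components of the complement in $\fa_+$ of the hyperplanes $\ker h$, taken over all walls of type I which contain $t$. We call a chamber $C$ \emph{admissible} if the following holds:
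\begin{quote}
whenever $\alpha\in\Pi\cap\fa$ and the hyperplane $\alpha^\vee=0$ contains a facet of $C$, the divisor of type II attached to $\alpha$ which contains $t$ is a wall.
\end{quote}

\begin{proposition}\label{chamber}
Let $C$ be a chamber of $t$. There are a weight $\lambda_C\in t$, a hypersurface $B_C\subset\bA$ and a simple module $M(t,C)\in\cO$ such that every $\lambda$ in
\[
G_C=\bigl(\lambda_C+(\Lambda\cap C)\bigr)\setminus B_C
\]
is regular and satisfies $L(\lambda)\simeq M(t,C)$.
\end{proposition}

\begin{proof}
Choose $\gamma\in\Lambda\cap C$ at which the leading form of an equation of $B$ does not vanish. A fixed path in $t$, shifted by $m\gamma$, consists of good points outside $B$ when $m\gg0$. So for $m\gg0$ the module $L(\lambda+m\gamma)$ depends neither on $m$ nor on $\lambda\in t$. Call it $M$.

Fix a dominant $\lambda_0\in t$ and put $G=\lambda_0+(\Lambda\cap C)$. Call a regular point $\mu\in G$ \emph{terminal} if it is equivalent to none of the points $\mu+k\gamma$, $k\ge1$. Let $T$ be the Zariski closure of the set of terminal points. By \eqref{edge}, $T$ is disjoint from $\bA_{k\gamma}$ for all $k\ge1$, so $T\ne\bA$.

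If $\lambda\in G$ is regular and $L(\lambda)\not\simeq M$, then $\lambda$ is equivalent to a terminal point $\lambda+k\gamma$ with $k\ge0$. Let $T'$ be a component of $T$. It suffices to show that the points $\lambda\in\lambda_C+C$ for which this terminal point lies in $T'$ are confined to a hypersurface, once $\lambda_C\in G$ is deep enough in the cone.

This is clear if $T'+\CC\gamma$ is not dense in $\bA$. So assume that $T'$ is a hypersurface which is not stable under $\gamma$. If $T'$ is a hyperplane parallel to some $\ker h$ which does not meet $C$, we choose $\lambda_C$ so that $\lambda_C+C$ misses $T'$. In the remaining cases we claim that there is a $k_1$ such that for very general $\nu\in T'$
\begin{equation}\label{jump}
\nu-k\gamma\sim\nu+k'\gamma\qquad\text{for all }k,k'\ge k_1.
\end{equation}

Suppose first that $T'$ is a hyperplane parallel to some $\ker h$ which meets $C$. It contains a point of $t$, so its divisor is of type I and is not a wall. Since $h(\gamma)\neq0$, \eqref{jump} follows.

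Otherwise $T'$ is not a hyperplane with rational direction. Then its stabilizer $\Lambda'\subset\Lambda$ is a direct summand of corank at least two, and all points of $\nu+\Lambda$ are good. Use a basis of $\Lambda$ adapted to $\Lambda'$, with the corresponding $B$. The point $\nu+\eta$ lies in $B$ only if $T'+\eta\subset B$, and this happens for finitely many cosets $\eta+\Lambda'$. The complement of a box in $\ZZ^m$ is connected for $m\ge2$, and $\gamma\notin\Lambda'$. So again \eqref{jump} follows.

The point $\nu$ is regular and does not lie in $\bA_{k'\gamma}$, so $\nu\not\sim\nu+k'\gamma$. By \eqref{jump}, $\nu-k\gamma\not\sim\nu$ for $k\ge k_1$. Hence $T'-k\gamma$ is disjoint from the open set $\bA_{k\gamma}$ for $k\ge k_1$. The points $\lambda$ in question therefore lie in $\bigcup_{0\le k<k_1}(T'-k\gamma)$.
\end{proof}

Any two sets of the form $G_C$ intersect, so $M(t,C)$ is determined by $Y$, $t$ and $C$.

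\begin{theorem}\label{main}
Let $Y$ run through representatives of the finitely many equivalence classes of coherent families of $A$, let $t$ run through the integral cosets in $\bA/\Lambda$, and let $C$ run through the admissible chambers of $t$.

{\rm(a)} The modules $M(t,C)$ are faithful simple $(A,\kk)$-modules. Every faithful simple $(A,\kk)$-module is isomorphic to exactly one of them. For $A=U(\g)/I$ they are all the simple bounded $(\g,\kk)$-modules with annihilator $I$.

{\rm(b)} Fix $\lambda_0\in t$. The highest weights of the $\kk$-types of $M(t,C)$ lie in $\lambda_0+\Sigma$. For all $\gamma\in\Lambda$ outside a hypersurface in $\fa$, the multiplicity of the highest weight $\lambda_0+\delta_j+\gamma$ is $d(\delta_j)$ if $\gamma\in C$, and $0$ otherwise.
\end{theorem}

\begin{proof}
\emph{Step 1. If $C$ is admissible, then $M=M(t,C)$ is $\kk$-finite.} The module $M$ is $\alpha$-finite for $\alpha\in\Pi_0$, because this is a closed condition on $Y$. Suppose that it is not $\alpha$-finite for some $\alpha\in\Pi\setminus\Pi_0$. Let $\lambda\in G_C$ and $n=\pr{\lambda+\rho}{\alpha^\vee}$. By Lemma \ref{key},
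\begin{equation}\label{near}
L(\nu)^{\nu-n\alpha}\ne0\quad\text{for all regular $\nu$ in a Zariski neighborhood of $\lambda$.}
\end{equation}
Subtracting $n\alpha$ preserves $\fl$-dominance. So $\nu-n\alpha$ is good if $\nu$ is very general in $\bA$ or in a divisor of type I. Taking $\nu$ very general in $\bA$, we get $-n\alpha\in\Sigma$. Since $n$ is unbounded on $G_C$, it follows that $\alpha\in\fa$.

Let $D\supset t$ be a wall of type I, with $h>0$ on $C$. Suppose $\lambda\in H_k$ with $k\ge k_0$, and write $-n\alpha=\delta_j+\gamma$ with $\gamma\in\Lambda$. Apply \eqref{near} to a very general $\nu\in H_k$. By \eqref{mult} and (W1) we must have $k+h(\gamma)>-k_0$. So $h(\lambda-\lambda_C)-nh(\alpha)$ is bounded below by a constant independent of $\lambda$. Take $\lambda=\lambda_C+mv$ with $v\in\Lambda\cap C$ general, and let $m\to\infty$. This gives $h(s_\alpha v)\ge0$.

Thus $v+s_\alpha v$ lies on the hyperplane $\alpha^\vee=0$ and satisfies strictly all the other inequalities which define $C$. So this hyperplane contains a facet of $C$. By admissibility and (W2), $M$ is $\alpha$-finite, a contradiction. Hence $M$ is $\alpha$-finite for all $\alpha\in\Pi$, and it is an $(A,\kk)$-module.

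\emph{Step 2. If $M(t,C)$ is $\kk$-finite, then $C$ is admissible.} Suppose that $\alpha\in\Pi\cap\fa$ and that $\alpha^\vee=0$ contains a facet of $C$. Let $D=\bigcup H_k$ be the corresponding divisor through $t$. For $k\gg0$ the set $G_C\cap H_k$ is Zariski dense in $H_k$. Since $\alpha$-finiteness is a closed condition on $H_k$, the module $L^+$ is $\alpha$-finite.

\emph{Step 3. The list is complete.} Let $M$ be a faithful simple $(A,\kk)$-module. By Lemma \ref{dense}, $\Spm M\cap Y$ is dense in some coherent family $Y$. The same is then true for every equivalent family, so we may assume that $Y$ is one of our representatives. The regular $\lambda$ with $L(\lambda)\simeq M$ are dominant, dense in $\bA$, and lie in a single coset $t$. Outside a hypersurface, every dominant weight in $t$ belongs to one of the sets $G_C$. So $M\simeq M(t,C)$ for some $C$, which is admissible by Step 2.

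\emph{Step 4. There are no repetitions.} Suppose that two modules in the list are isomorphic. Then a regular point of one family is carried by some $\tau_\eta$ to a regular point of the other. So the families are equivalent, hence equal, and the cosets coincide. The chambers coincide by (W1).

Part (b) follows from \eqref{mult}, Proposition \ref{chamber} and Step 4, which applies to all chambers, admissible or not.
\end{proof}

\begin{corollary}\label{noroot}
Suppose that no simple root lies in $\fa$. Then all chambers of all integral cosets are admissible. In particular, if $\bA$ contains an integral weight, then $A$ has a faithful simple bounded module.
\end{corollary}

\section{Walls and parabolic induction}

Let $D$ be a divisor of type I or II. In type I choose a rational coweight $\tilde h\in\ft$ which vanishes on $\Pi_0$ and restricts to $h$ on $\fa$. In type II put $\tilde h=\alpha^\vee$. Choose $w\in W$ such that $y=w\tilde h$ is dominant and $w\Pi_0$ consists of positive roots. If $\lambda$ is a good very general point of $H_k$, then $w\cdot\lambda$ is also good.

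We call a module \emph{$y$-highest} if the real parts of the eigenvalues of $y$ are bounded above. For $A=U(\g)/I$, a simple $y$-highest module is the simple quotient of a module induced from the parabolic subalgebra $\g^y\oplus\g_{>0}$. For the Weyl algebra it has the form $S(V_{<0})\otimes N_0$, with $N_0$ a simple $A(V^y)$-module. Here the subscripts refer to the eigenvalues of $y$.

\begin{theorem}\label{walls}
Let $\lambda\in H_k$ be very general, where $k\le-k_0$ in type I and $k\ge k_0$ in type II. Put $\lambda'=\lambda$ in type I and $\lambda'=s_\alpha\cdot\lambda$ in type II. Then $D$ is a wall if and only if some simple $y$-highest module in $\cO$ contains the $U(\kk)\otimes Z$-module $E(w\cdot\lambda')\otimes\sigma_\lambda$.
\end{theorem}

\begin{proof}
Call $N\in\cO$ \emph{$\tilde h$-bounded} if $\operatorname{Re}\tilde h$ is bounded above on the highest weights of its $\kk$-composition factors. By Lemma \ref{bg}(b), the condition of the theorem says that some simple $\tilde h$-bounded module $N$ contains $E(\lambda')\otimes\sigma_\lambda$.

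In type I such a module can only be $L(\lambda)=L^-$. All its composition factors have good highest weights. By \eqref{mult} it is $\tilde h$-bounded if and only if $L^-\not\simeq L^+$.

Let $D$ be of type II. Put $n=\pr{\lambda+\rho}{\alpha^\vee}$, $e=e_\alpha$, $f=f_\alpha$ and $d=d(0)$. Suppose that $N$ exists. It is not $\alpha$-finite, so $f$ acts injectively on it. As in the construction of Enright's functor in \cite{De}, $f^{-n}$ carries the singular vectors of weight $s_\alpha\cdot\lambda$ in $N$ to singular vectors of weight $\lambda$ in $N[f^{-1}]$. Hence $L(\lambda)=L^+$ is a subquotient of $N[f^{-1}]$. It is not $\tilde h$-bounded, so it is a subquotient of $N[f^{-1}]/N$, where $f$ acts locally nilpotently. Thus $D$ is a wall.

Conversely, suppose that $L(\lambda)$ is $\alpha$-finite. Take a very general line $\{\lambda+\epsilon\xi\}$ in $\bA$ through $\lambda$, with $\pr\xi{\alpha^\vee}=1$. Let $\mathcal J\subset A$ be the left ideal of elements which annihilate $L(\nu)^\nu$ for all regular $\nu$ on this line. By Lemma \ref{open}, $\mathbb L=A/\mathcal J$ is torsion free for the right action of $R$, which factors through $\CC[\epsilon]$. The module $P=\mathbb L/\mathbb L\epsilon$ lies in $\cO$, is $\fl$-finite, and is generated by the singular vector $1$ of weight $\lambda$. Evaluation at $\lambda$ gives a surjection
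\[
\varphi:P\to\Hom_\CC(\sigma_\lambda,L(\lambda))\simeq L(\lambda)^{\oplus d}.
\]

We claim that $\dim P^{\lambda+\gamma}\le d\cdot d(\gamma)$ whenever $\lambda+\gamma$ is good. For very general $\nu$ on the line, $S_\gamma$ acts on $\sigma_\nu$ through a space of dimension at most $d\cdot d(\gamma)$. An element $s\in S_\gamma$ annihilates $\sigma_\nu$ if and only if $\tr(s's|\sigma_\nu)=0$ for all $s'\in S_{-\gamma}$, and these traces are rational in $\epsilon$. So the image of $S_\gamma$ in $\mathbb L$ is a torsion free $\CC[\epsilon]$-module of rank at most $d\cdot d(\gamma)$. Its fiber at $\epsilon=0$ has at most this dimension, and the claim follows from Lemma \ref{step}(a).

By \eqref{mult}, $\varphi$ is therefore bijective on $P^\lambda$, and on $P^{\lambda+\gamma}$ whenever $\lambda+\gamma$ is good and $\pr\gamma{\alpha^\vee}\gg0$. An $\fl$-dominant weight in $\lambda+Q$ on which $\alpha^\vee$ is positive is good. Hence $\ker\varphi$ is $\tilde h$-bounded.

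The vector $f^n\cdot1$ lies in $\ker\varphi$. It is nonzero. Otherwise $f^n\equiv a\epsilon\pmod{\mathcal J}$ for some $a\in A$. Since $e^nf^n\equiv\epsilon q(\epsilon)$ with $q(0)\ne0$, we would get $e^na\equiv q(\epsilon)$, and so $L(\lambda)^\lambda\subset e^nL(\lambda)$. This is impossible in an $\alpha$-finite module, because $e^n$ annihilates the $n$-dimensional simple $\fsl(2)$-module.

So $f^nP^\lambda$ contains a copy of $\sigma_\lambda$. Over $\kk$ it generates $E(s_\alpha\cdot\lambda)\otimes\sigma_\lambda$, because the generalized Verma module with this highest weight is simple. For $N$ take a simple quotient of the $A$-module which it generates.
\end{proof}

This ties the walls to highest weight modules. Let $A=U(\g)/I$, and let $N_0$ be the top $y$-eigenspace of the module in Theorem \ref{walls}. By Duflo's theorem, $N_0$ has the same annihilator as a simple $\g^y$-module with some highest weight $\kappa$. The simple $\g$-module with highest weight $\kappa$ is then annihilated by $I$. So $\kappa$ belongs to a finite set, and the wall satisfies $\pr{w\cdot\lambda}y\in\kappa(y)+\pr Qy$.

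\section{Classification and $\kk$-characters of modules over the Weyl algebra}\label{weyl}

In this section $A=A(V)$, where $(V,\omega)$ is a multiplicity free symplectic $K$-module. The algebra $A$ is simple, so all nonzero modules are faithful.

A \emph{step} is a highest weight vector $v\in V$ with $\omega(\kk v,v)=0$. Let $\chi$ be its weight. Let $\fm\oplus\fu_v$ be the Levi decomposition of the stabilizer of $\CC v$, and $\fu_v^-$ the opposite nilradical. The space $\kk v=\CC v\oplus\fu_v^-v$ is isotropic, and $V'=(\kk v)^\perp/\kk v$ is a symplectic $\fm$-module. Its weights are obtained from those of $V$ by removing $\pm\chi$ and $\pm(\chi-\beta)$ for the roots $\beta$ of $\fu_v$.

A \emph{chain} is a sequence of steps $v_1,\dots,v_r$, taken successively in $V,V',\dots$, which ends with the zero module. This is the procedure of Knop \cite{Kn1,Kn2}. He shows that $V'$ is again multiplicity free and that the weights $\chi_1,\dots,\chi_r$ of the steps are linearly independent.

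\begin{lemma}\label{local}
The functor $N\mapsto N^{\fu_v}$ is an equivalence from the $A[v^{-1}]$-modules on which $\fu_v$ acts locally nilpotently to the modules over $A(V')\otimes\cD(\CC^*)$, where $v$ is the coordinate on $\CC^*$. The action of $\fm$ on $N^{\fu_v}$ is the sum of its action through $A(V')$ and of
\[
\bigl(v\partial_v+\tfrac12+\tfrac12\dim\fu_v\bigr)\chi-\rho(\fu_v),
\]
where $\rho(\fu_v)$ is half the sum of the roots of $\fu_v$.
\end{lemma}

\begin{proof}
Let $P_u$ be the group of $\fu_v$. It acts simply transitively on the hyperplane $v=1$ in $(\kk v)^*$: the orbit of the point of weight $-\chi$ is open, and it is closed since $P_u$ is unipotent. So the commuting elements of $v^{-1}\fu_v^-v$ generate a copy of $\CC[P_u]$, and together with $\fu_v$ they generate $\cD(P_u)$.

These commuting elements are ad-locally nilpotent. By Kashiwara's lemma, $A[v^{-1}]=\cD(P_u)\otimes A'$, where $A'$ is the centralizer of $\cD(P_u)$. It is the Hamiltonian reduction of $A[v^{-1}]$ along $\fu_v^-v$, that is, $A(V')\otimes\cD(\CC^*)$. A $\cD(P_u)$-module on which $\fu_v$ is locally nilpotent equals $\CC[P_u]\otimes N^{\fu_v}$. This gives the equivalence, and also $N^{\fu_v}\simeq N/(\fu_v^-v)N$. In this quotient each weight $\chi-\beta$ of $\fu^-_vv$ contributes $\frac12(\chi-\beta)$ to the action of $\fm$.
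\end{proof}

Fix a chain. Let $\fa=\sum\CC\chi_i$, let $\fl$ be its centralizer, and let $\rho_\fl$ be half the sum of the positive roots of $\fl$. Put $\bar\lambda=\lambda+\rho-\rho_\fl$.

\begin{theorem}\label{chains}
Every chain determines a coherent family with
\[
\bA=\{\lambda:\bar\lambda\in\fa\},\qquad \Sigma=\Lambda=\ZZ\chi_1\oplus\dots\oplus\ZZ\chi_r,\qquad d(0)=1.
\]
Every simple $(A,\kk)$-module belongs to the family of a chain.
\end{theorem}

\begin{proof}
Apply Lemma \ref{local} $r$ times. The $\cD((\CC^*)^r)$-module $v_1^{s_1}\cdots v_r^{s_r}\CC[v_1^{\pm1},\dots,v_r^{\pm1}]$ gives an $\fl$-finite module $N(s)\in\cO$ whose singular vectors are the monomials. Their weights fill one coset of $\Lambda_0=\sum\ZZ\chi_i$ in $\bA$. The algebra $Z$ acts on them by polynomials in the Euler operators. This defines a closed subset $Y\subset\cX$ isomorphic to $\bA$. For every good $\lambda\in\bA$, the corresponding module $L(\lambda)$ is a subquotient of some $N(s)$, so
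\begin{equation}\label{inY}
\Spm L(\lambda)\subset Y\cap(\lambda+\Lambda_0).
\end{equation}
For small $\epsilon>0$ the vector $\sum\epsilon^i\chi_i$ is positive on the simple coroots outside $\fl$. Lemma \ref{dense}, applied to a very general $L(\lambda)$, now shows that $Y$ is a coherent family and that $\Lambda$ has finite index in $\Lambda_0$.

It remains to show that $N(s)$ is simple for very general $s$. It has finite length; let $N_1$ be a simple submodule. By Lemma \ref{local} and induction on $r$, $N(s)$ is simple over $A[v_1^{-1}]$. So $v_1$ is locally nilpotent on $N(s)/N_1$. On the other hand $v_1$ is injective on $N_1$. By Lemma \ref{open} it is then not locally nilpotent on any very general $L(\lambda)$. Hence $N(s)=N_1$.

Now let $M$ be a simple $(A,\kk)$-module. We claim that, if $V\neq0$, some step does not act locally nilpotently on a given nonzero $[\kk,\kk]$-finite $A$-module. The vectors which do act locally nilpotently form an isotropic subspace $V_0$, stable under $[\kk,\kk]$. Suppose that all steps lie in $V_0$. Then $V$ has no summand $F\oplus F^*$ with $F$ and $F^*$ isotropic. So $V$ is a sum of pairwise non-isomorphic symplectic simple modules, none of which lies in $V_0$. Their highest weight vectors are not steps, so twice their highest weights are roots. Thus they are the natural modules of distinct ideals $\fsp(2m)$ of $\kk$. For such a highest weight vector $v$, the element $v^2$ is the image of a root vector. So $v\in V_0$, a contradiction.

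We localize at the step just found, take $\fu_v$-invariants, and repeat. This produces a chain and a nonzero map from $M$ to the $A$-module attached to a $\cD((\CC^*)^r)$-module on which the Euler operators are diagonalizable. Hence $M$ embeds in some $N(s)$, and $\Spm M\subset Y$.
\end{proof}

For these families $L(\lambda)$ is defined for all good $\lambda\in\bA$. With the notation of Theorem \ref{walls} put
\[
c=\tfrac12\tr(y|V_{>0})-\tfrac12\tr(y|\kk_{>0}).
\]

\begin{lemma}\label{top}
Let $D$ be a divisor of type I or II and let $\lambda\in H_k$ be good and very general. Assume that $\Spm L(\lambda)$ does not meet $H_{k'}$ for $k'>k$. Then $\pr{\lambda+\rho}{\tilde h}=-c$. Moreover $c>0$ in type I, and $c>-1$ in type II.
\end{lemma}

\begin{proof}
By Lemma \ref{bg}(b), the module $L(w\cdot\lambda,\sigma_\lambda)$ is $y$-highest with top eigenvalue $\pr{w\cdot\lambda}y$. It has the form $S(V_{<0})\otimes N_0$, and $y$ acts on $N_0$ by $-\frac12\tr(y|V_{>0})$. This gives the equality.

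The module $N_0$ is faithful over $A(V^y)$. By \eqref{inY} it is a direct sum of simple $\kk^y$-modules with highest weights in $w\cdot H_k$. As $\lambda$ is very general, the support of $A(V^y)^{K^y}$ over $Z(\kk^y)$ is the image of a translate of $w\ker h$. By Luna's theorem \cite{Lu}, $\CC[V^y]^{K^y}$ is finite over $\CC[V]^K$, hence over $S(\kk^y)^{K^y}$. So \eqref{cone} holds for $V^y$. After conjugation by $K^y$, the semisimple part of $\Phi(u)$ for a general $u\in V^y$ is therefore a general element of $w\ker h$.

The stabilizer of $u$ centralizes this element. So the graded map $\kk_{>0}\to V_{>0}$, $\xi\mapsto\xi u$, is injective in type I. In type II its kernel lies in $\CC e_{w\alpha}$, which has degree $2$. It remains to show that this map is not surjective. If it were, then a Chevalley involution would give $\kk_{<0}u=V_{<0}$ for general $u$ as well. Then $KV^y$ would be dense in $V$, and $X_\kk\cap\ft^*$ would have dimension $r-1$. This contradicts \eqref{cone}.
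\end{proof}

\begin{theorem}\label{characters}
For the family of a chain, every wall of type I has the form $\{\lambda: h(\bar\lambda)\in\frac12+\ZZ\}$. For every admissible chamber $C$ of an integral coset $t$,
\[
M(t,C)\simeq\bigoplus_{\lambda\in t\text{ dominant},\ \bar\lambda\in C}V_\lambda
\]
as a $\kk$-module.
\end{theorem}

\begin{proof}
Let $D$ be a wall of type I and let $\lambda$ be very general in any $H_k$. Since $L(\lambda)$ is faithful, $h$ is unbounded on its spectrum. So $L(\lambda)$ is $L^+$ or $L^-$. Apply Lemma \ref{top} to $h$ and to $-h$; the number $c$ is the same for both. The largest value of $h(\bar\lambda)$ on $\Spm L^-$ is $-c<0$, and the smallest value on $\Spm L^+$ is $c$. These must be consecutive values, so $c=\frac12$. By Lemma \ref{open}, for every good $\lambda\in D$ we get
\begin{equation}\label{side}
S_\gamma L(\lambda)^\lambda=0\quad\text{if $\gamma\in\Lambda$ and $h(\bar\lambda)$, $h(\bar\lambda+\gamma)$ have opposite signs.}
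\end{equation}

Let $D$ be a wall of type II. A good point of $D$ has $\pr{\lambda+\rho}{\alpha^\vee}\ge1$. By Lemma \ref{top}, $L(\lambda)=L^+$ for every good very general point of every $H_k$. So $L(\lambda)$ is $\alpha$-finite for all good $\lambda\in D$.

If $\lambda\in t$ is dominant, then $\bar\lambda\in\fa_+$. By \eqref{inY} and \eqref{side}, all $\kk$-types of $M(t,C)$ are among those listed, and they have multiplicity one.

Conversely, let $\lambda\in t$ be dominant with $\bar\lambda\in C$. Suppose that $L(\lambda)$ is not $\alpha$-finite, and put $n=\pr{\lambda+\rho}{\alpha^\vee}$. By Lemma \ref{key}, $n\alpha\in\Lambda$ and $S_{-n\alpha}L(\lambda)^\lambda\ne0$. By \eqref{side}, $\bar\lambda$ and $s_\alpha\bar\lambda$ lie on the same side of each wall of type I through $t$. Their midpoint lies on a facet of $C$ contained in $\alpha^\vee=0$. This contradicts admissibility and the statement on type II above. So $L(\lambda)$ is $\kk$-finite. By \eqref{inY} and Theorem \ref{main} it equals $M(t,C')$ for some $C'$, and $C'=C$ by \eqref{side}.
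\end{proof}

The even part $A_0$ of $A$ is the quotient of $U(\fsp(V))$ by the annihilator of the oscillator representation.

\begin{corollary}
Every $M(t,C)$ is a direct sum of two simple multiplicity free $(\fsp(V),\kk)$-modules, distinguished by the parity of the sum of the coordinates of their highest weights in the basis $\chi_1,\dots,\chi_r$. Every simple $(A_0,\kk)$-module arises exactly once in this way.
\end{corollary}

\begin{proof}
The module $N(s)$ is $\ZZ/2$-graded by this parity, and the $\kk$-types of $M(t,C)\subset N(s)$ are homogeneous. So every simple $(A,\kk)$-module admits a grading. The algebra $A$ is strongly graded, so taking the even part is an equivalence from graded $A$-modules to $A_0$-modules.
\end{proof}

\begin{example}
Let $\kk=\fsl(2)$ and $V=S^3\CC^2$, so that $\kk$ is the principal subalgebra of $\fsp(4)$. Here $Z$ is generated by the Casimir element, $\bA=\CC$ and $\Lambda=3\ZZ$. The only simple $y$-highest module is $S(V_{<0})$. It is the sum of the Verma modules with highest weights $-2-3j$ and $-3-3j$, $j\ge0$. By Theorem \ref{walls} the walls are the cosets $3\ZZ$ and $1+3\ZZ$. We recover the two modules $V_0\oplus V_3\oplus\cdots$ and $V_1\oplus V_4\oplus\cdots$ of \cite[Section 10]{PS}.
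\end{example}

\begin{example}
In the following cases no simple root lies in $\fa$, and $\bar\lambda\in\Lambda$ for all integral $\lambda\in\bA$. By Theorem \ref{characters} an integral coset lies on no wall of type I. So a family contributes exactly one module if $\bA$ has integral points, and none otherwise. Fundamental weights are numbered as in Bourbaki.

(a) Let $(\kk,\chi)$ be one of $(\fsl(6),\omega_3)$, $(\fsp(6),\omega_3)$, $(\fso(11),\omega_5)$, $(\fso(12),\omega_6)$, $(E_7,\omega_7)$, and let $V=V_\chi$. Then $\dim V=2+2\dim\fu_v$, so the only chain has length one. The unique simple $(A,\kk)$-module is $\bigoplus_{n\ge0}V_{n\chi}$.

(b) For the spin module of $\fso(13)$ the only chain has weights $\frac12(1,1,1,1,1,1)$ and $\frac12(1,1,1,-1,-1,-1)$. The unique simple $(A,\kk)$-module is $\bigoplus_{m,n\ge0}V_{m\omega_3+n\omega_6}$.

(c) Let $\kk=\fsp(2m)\oplus\fso(p)$ with $p\ge3$, and $V=\CC^{2m}\otimes\CC^p$. A step replaces $(m,p)$ by $(m-1,p-2)$. If $p\le2m$ is even, there are two choices for the last step, and hence two simple modules. If $p<2m$ is odd, there is no chain and no module. If $p>2m$, there is one chain, and $\bA$ has integral points only when $p$ is even or $p=2m+1$. So there is one simple module in these cases, and none for odd $p>2m+1$.
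\end{example}

\end{document}
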